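\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\F{\mathcal F}
\def\cC{\mathcal C}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\eps{\varepsilon}

\title{Persistence criteria for populations of individuals\\ with arbitrary non-local dispersal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the population of individuals that lies behind the non-local equation
$$\partial_t u=J\star u-u+f(u).$$
It is a birth and death system on $\Z^N$ whose offspring are dispersed by a summable kernel $J$, and its simplest instance is the long-range contact process. We assume nothing about the tail, the symmetry or the regularity of $J$. We prove that the population persists if and only if it meets a criterion involving a bounded region and a bounded time, and that the survival probability is a continuous function of the kernel and of the demographic rates. In particular, the critical contact process dies out for every summable kernel, and a persistent population can always do without its long jumps. We also obtain criteria that are uniform over all kernels and all dimensions. The critical rate of the contact process is bounded by an absolute constant, and it tends to the value predicted by the deterministic equation exactly when the largest atom of the kernel tends to zero.
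\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns species, such as trees, whose offspring occasionally travel very far. Their density is usually described by the equation
\begin{equation}\label{pde}
\partial_t u=J\star u-u+f(x,u)\quad\text{in }\R^+\times\R^N,
\end{equation}
with a dispersal kernel $J$ and a growth term $f$. Berestycki, Coville and Vo \cite{BCV} treated KPP terms $f$ with a bounded niche. When $J$ has compact support, they proved that the species persists exactly when the generalised principal eigenvalue of the linearisation at $0$ is negative. For fat tails they found a necessary condition and a sufficient one, the latter in terms of large balls, and asked whether the two agree. They also described the influence of the range of dispersal. Two general questions lie behind their work.
\begin{itemize}
\item[(Q1)] Can persistence always be detected in a bounded region, or may it rest on arbitrarily long jumps?
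\item[(Q2)] Which features of the kernel decide persistence?
\end{itemize}

For \eqref{pde} these are questions of linear spectral theory; see \cite{BCV2,Br,TZ} for later developments. However, \eqref{pde} allows arbitrarily small densities to grow, and the tail of $J$ acts where the density is far below one individual. In a homogeneous habitat the deterministic criterion is $f'(0)>0$, whatever the kernel. Following Mollison \cite{Mo} and Durrett and Levin \cite{DL}, we therefore put (Q1) and (Q2) to the underlying population of individuals. Such a population always dies out in a bounded niche, so we take the habitat to be homogeneous and unbounded. Persistence is then no longer governed by the linearisation.

Each patch $x\in\Z^N$ holds $\eta(x)\in\{0,\dots,\kappa\}$ individuals. When $\eta(x)=k$, this number changes as follows:
\begin{equation}\label{model}
k\to k+1\ \text{ at rate }\ b_k+J\star\eta(x)\quad(k<\kappa),\qquad
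k\to k-1\ \text{ at rate }\ d_k .
\end{equation}
Our standing assumptions are the following.

\medskip
\textbf{(H1)} $J:\Z^N\to[0,\infty)$ satisfies $J(0)=0$ and $|J|:=\sum_yJ(y)<\infty$.

\textbf{(H2)} $b_0=b_\kappa=d_0=0$, $b_k\ge0$, and $d_k>0$ for $1\le k\le\kappa$.
\medskip

\noindent In one statement we also use the analogue of the KPP condition.

\medskip
\textbf{(H3)} $b_k/k$ is nonincreasing and $d_k/k$ is nondecreasing for $1\le k\le\kappa$.
\medskip

\noindent Formally, if $|J|=1$, $b_k=\nu b(k/\nu)$, $d_k=\nu d(k/\nu)$ and the patches are large, then $u=\eta/\nu$ obeys the lattice form of \eqref{pde} with $f(u)=u+b(u)-d(u)$. The case $\kappa=d_1=1$ is the contact process of Harris \cite{Ha}. We denote by $\theta=\theta(J,b,d)$ the probability that the population started from one individual never dies out. The population \emph{persists} if $\theta>0$.

For nearest-neighbour dispersal, (Q1) is answered by the theorem of Bezuidenhout and Grimmett \cite{BGri}: survival is equivalent to a finite-volume condition, and so the critical contact process dies out. Bezuidenhout and Gray \cite{BGra} extended this to attractive spin systems of finite range. For infinite range, the closest work we know is that of Bethuelsen and Namugera \cite{BN}, who adapt the method to kernels with sufficiently fast polynomial decay. Other methods apply to spread-out power laws above the upper critical dimension \cite{CS} and to nonamenable groups \cite{Sw}. To our knowledge, the case of a general summable kernel has remained open, even on $\Z$. For static long-range percolation the corresponding statement is false: on $\Z$, with tail $|x|^{-2}$, the transition is discontinuous and every truncation destroys percolation \cite{AN}.

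As for (Q2), the critical rate of the contact process is known to approach its deterministic value in high dimension \cite{Gr} and for rescalings of a fixed kernel \cite{BDS}. These results use the particular shape of the kernel.

\subsection{Main results}

Our first theorem answers (Q1) for all kernels.

\begin{theorem}\label{thm1}
Assume (H1)--(H2).
\begin{itemize}
\item[(i)] There is an absolute constant $\eps_0>0$ such that the population persists if and only if the finite-volume condition $\cC(\eps_0)$ of Definition \ref{def} holds.
\item[(ii)] For fixed $N$ and $\kappa$, the survival probability $\theta$ is a continuous function of $(J,b,d)$, the kernels being given the $\ell^1$ norm.
\item[(iii)] If the population persists, then for some $R<\infty$ and $\eps>0$ it also persists with the kernel $(1-\eps)J\chi_R$.
\end{itemize}
\end{theorem}

We turn to (Q2). An isolated patch founded by one immigrant lives, on average, a total of
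$$\Theta:=\sum_{k=1}^{\kappa}k\,\frac{b_1\cdots b_{k-1}}{d_1\cdots d_k}$$
units of individual time. It therefore emits on average $\cR:=|J|\,\Theta$ dispersers. This is the metapopulation reproduction number of Metz and Gyllenberg \cite{MG}.

\begin{theorem}\label{thm2}
Assume (H1)--(H2), and fix $\kappa$, $b$ and $d$.
\begin{itemize}
\item[(i)] If (H3) holds and $\cR\le1$, the population dies out.
\item[(ii)] For every $\rho>1$ there is $\sigma>0$ such that the population persists whenever $\cR\ge\rho$ and $\|J\|_\infty\le\sigma$.
\item[(iii)] There is $\lambda^*<\infty$ such that the population persists whenever $|J|\ge\lambda^*$.
\end{itemize}
The constants $\sigma$ and $\lambda^*$ depend neither on the kernel nor on the dimension.
\end{theorem}

Part (i) is elementary. It shows that the condition on $\cR$ in (ii) is sharp. For the contact process with $J=\lambda\mu$, set $\lambda_c(\mu):=\inf\{\lambda\ge0:\theta>0\}$. The deterministic equation predicts the value $1$ when $\mu$ is a probability.

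\begin{corollary}\label{cor}
Consider the contact process, and let $\mu$ be any probability on $\Z^N\setminus\{0\}$.
\begin{itemize}
\item[(i)] The process dies out at $\lambda=\lambda_c(\mu)$, and $\lambda_c(\mu\chi_R)\to\lambda_c(\mu)$ as $R\to\infty$.
\item[(ii)] We have $1+\frac13\|\mu\|_\infty^2\le\lambda_c(\mu)\le\lambda^*$, with an absolute constant $\lambda^*$. Along any sequence of such laws, in any dimensions, $\lambda_c(\mu_i)\to1$ if and only if $\|\mu_i\|_\infty\to0$.
\item[(iii)] If $J\ge0$ is not summable and $J(0)=0$, the process with kernel $J\chi_R$ survives for all large $R$.
\end{itemize}
\end{corollary}

Part (iii) settles the truncation question for the contact process in every dimension. It was answered under additional conditions on $J$ in \cite{ELV,AHLV}.

\subsection{Remarks on the proofs}

The outline is that of \cite{BGri}. Survival forces many exits from a large region, Harris' inequality shares these exits among the sides of the region, and successive steps are steered so as to dominate oriented percolation. Tilting the region to compensate for a drift is an idea of \cite{BGra}. The approximation of a diffuse kernel by a branching process is classical \cite{BDS}.

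With a fat tail this outline breaks down, because the exits may be spread over so many length scales that no single scale receives enough of them. The main new ingredient is Lemma \ref{lem-double}. Exits spread over many scales found colonies in disjoint regions, and this doubles the population. The doubled population needs only half as much of the tail to double again. Repeating this would use up only a small part of the tail, so at some stage one scale must receive many exits.

Two further devices make the constants independent of the kernel. We embed $\Z^N$ in $\R$ and steer in that one direction only. We also replace the fully occupied box of \cite{BGri} by a single long-lived individual.

The paper is arranged as follows. Section \ref{sec-eco} interprets the results, and Section \ref{sec-pre} collects the tools. In Section \ref{sec-crit} we state the criterion and prove that it is sufficient. Section \ref{sec-tail} deals with the tails. Theorem \ref{thm1} is proved in Section \ref{sec-cont}, and Theorem \ref{thm2} and Corollary \ref{cor} in Section \ref{sec-asym}.

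\subsection{Notations}
\begin{itemize}
\item $\chi_R$ is the characteristic function of the ball of radius $R$ in $\Z^N$.
\item $J(A):=\sum_{y\in A}J(y)$, the sum running over the patches in $A$.
\item A patch $x$ is \emph{occupied} if $\eta(x)\ge1$, and $\cN_t$ is the number of patches occupied at time $t$.
\item $C:=70$ throughout.
\item Constants may depend on $\kappa$, $b$ and $d$, unless they are called absolute.
\end{itemize}

\section{Ecological interpretation}\label{sec-eco}

Theorem \ref{thm1} says that very long jumps are never indispensable for persistence. However fat the tail is, a viable species stays viable when its seeds are lost beyond some finite distance. Moreover, the chance that a new population establishes itself goes to zero continuously as conditions deteriorate. Since (H3) is not assumed, this remains true with a local Allee effect.

Theorem \ref{thm2} identifies the feature of the kernel that matters. The count $\cR>1$ neglects dispersers that land in a patch occupied by their relatives. It becomes exact as soon as no single destination receives an appreciable share of the dispersers. Neither the mean distance nor the tail plays any role. For linear rates $b_k=bk$, $d_k=dk$ with $d>b$, the condition $\cR>1$ becomes $|J|+b-d>0$ as $\kappa\to\infty$. This is the deterministic criterion $f'(0)>0$.

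Consider finally the dispersal budget of \cite{HMMV,BCV}. The kernel of range $\ell$ is $\ell^{-m}\mu_\ell$, where $\mu_\ell$ is a probability with $\|\mu_\ell\|_\infty\to0$ as $\ell\to\infty$. For $0<m\le2$, all large ranges persist in the deterministic setting of \cite{BCV}. In \eqref{model} they all die out as soon as $m>0$, by Lemma \ref{lem-ext}: too few dispersers remain to make up for local extinctions. For $m=0$, all large ranges persist if $\cR>1$, and under (H3) no kernel of the same mass persists otherwise.

\section{Preliminaries}\label{sec-pre}

\subsection{The graphical construction}

We build all processes from independent Poisson processes of \emph{marks} on $[0,\infty)$. For $x\ne y$ and $1\le k\le\kappa$ there are three kinds.
\begin{itemize}
\item $k$-arrows from $x$ to $y$ occur at rate $J(y-x)$. Such an arrow is \emph{active} if $\eta(x)\ge k$. It then adds an individual to $y$, unless $y$ is full.
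\item $k$-births at $x$ occur at rate $b_k$, and add an individual if $\eta(x)=k$.
\item $k$-deaths at $x$ occur at rate $d_k$, and remove an individual if $\eta(x)=k$.
\end{itemize}
Only a $1$-death can empty a patch. Each mark acts monotonically. Hence the state increases with the initial state, the arrows and the births, and decreases with the deaths. We call a functional of the marks \emph{increasing} if it is monotone in this sense. By Harris' inequality \cite[Theorem 20.4]{LP}, decreasing events are positively correlated.

We use three elementary facts.

\textbf{(F1)} Start from one individual. The number of individuals born up to time $t$, the first one included, is dominated by a Yule process of rate $\beta=|J|+\max_k b_k$. Its mean is at most $e^{\beta t}$, and its second moment is finite.

\textbf{(F2)} The probability of an event determined by the trajectory on $[0,T]$ is continuous in $(J,b,d)$. Indeed, under the natural coupling two systems agree until an unshared mark hits an occupied patch. This happens at a rate at most $\kappa\|J-J'\|_1+\|b-b'\|_1+\|d-d'\|_1$ per occupied patch, and (F1) concludes.

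\textbf{(F3)} On survival, $\cN_t\to\infty$ almost surely. This follows from L\'evy's zero--one law, since extinction has probability bounded below from states with a bounded number of occupied patches.

We also need the standard comparison with oriented percolation.

\begin{theorem}\label{thm-perc}
For all $D\ge1$ and $\gamma>0$ there is $\gamma'>0$ with the following property. Let $(\mathcal G_k)$ be a filtration, and let $\omega(i,k)\in\{0,1\}$, $i\in\Z$, be $\mathcal G_{k+1}$-measurable. Suppose that, given $\mathcal G_k$, the row $\omega(\cdot,k)$ is $D$-dependent and each of its entries equals $1$ with probability at least $1-\gamma'$. Then, with probability at least $1-\gamma$, there is a sequence with $i_0=0$, $|i_{k+1}-i_k|=1$ and $\omega(i_k,k)=1$ for all $k$.
\end{theorem}

This is \cite[Theorem 0.0]{LSS}, applied row by row, together with the contour estimate for oriented site percolation \cite[Section 10]{Du}.

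\subsection{Strips and founders}

Choose an injective additive map from $\Z^N$ into $\R$, for instance the scalar product with a vector whose entries are rationally independent. From now on the patches form a countable subgroup $\Gamma$ of $\R$. We are free to multiply the embedding by any non-zero constant.

Given a velocity $v\in\R$, the \emph{position} of the patch $x$ at time $t$ is $x-vt$. An open interval $I$ of positions defines a strip in space-time. To \emph{confine} a process to $I$, we ignore the arrows that point out of the strip, and we empty each patch when it leaves the strip. A patch that is occupied when it leaves is said to be \emph{swept}. A confined process increases with $I$ and is dominated by the free one.

Fix $s\ge0$. The \emph{founder process} starts from one individual at the origin, and the $1$-deaths at the origin during $[0,s]$ are erased. It coincides with the ordinary process on the event that there is no such mark. This event has probability
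$$p:=e^{-d_1s}$$
and is independent of the founder process. Facts (F1)--(F3) hold for the founder process too, and (F1)--(F2) hold with confinement.

The next lemma shows that many occupied patches, however they are placed, are as good as one founder.

\begin{lemma}\label{lem-boost}
Let $H$ be an event for the founder process, free or confined, with $\P(H)\ge1-\eps$. Let $A$ be a set of $n$ patches. With probability at least $1-2\eps-4/(pn)$, there is $y\in A$ such that the ordinary process started from one individual at $y$ realises the translate of $H$ by $y$.
\end{lemma}

\begin{proof}
Let $S$ be the number of $y\in A$ with no $1$-death during $[0,s]$. Let $S'$ be the number of these $y$ for which the founder process at $y$ does not realise the translate of $H$. Then $S$ is binomial with parameters $n$ and $p$, and $\E S'\le\eps pn$. The conclusion holds unless $S'=S$. By the inequalities of Chebyshev and Markov,
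$$\P(S'=S)\le\P(S<pn/2)+\P(S'\ge pn/2)\le\frac4{pn}+2\eps.\qedhere$$
\end{proof}

\section{A persistence criterion}\label{sec-crit}

Given an integer $n$, a \emph{colony} is a set of $n$ patches occupied at the same time.

\begin{definition}\label{def}
Condition $\cC(\eps)$ holds if there are an embedding and numbers $s\ge0$, $n>4e^{d_1s}/\eps$, $v\in\R$ and $L,T>0$ such that, for the founder process confined to $(-CL,CL)$, each of the following events has probability larger than $1-\eps$:
\begin{itemize}
\item[$(A_+)$] at some time in $[0,T]$ there is a colony with positions in $[L,CL]$;
\item[$(A_-)$] at some time in $[0,T]$ there is a colony with positions in $[-CL,-L]$;
\item[$(A_0)$] at some time in $[T/4,T]$ there is a colony.
\end{itemize}
\end{definition}

Only finitely many patches are visited before time $T$, and the inequalities are strict. So the condition is unchanged if the process is also restricted to a large ball of $\Z^N$. By (F2), the condition remains true, with the same numbers, after a small change of $(J,b,d)$.

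\begin{proposition}\label{prop-suff}
For every $\gamma\in(0,1)$ there is $\eps>0$, depending on $\gamma$ only, such that the following holds. If $\cC(\eps)$ is satisfied with colony size $n$, then the population started from any $n$ occupied patches survives with probability at least $1-\gamma$. In particular, the population persists.
\end{proposition}

\begin{proof}
We measure positions in units of $L$ and time in units of $T$.

\emph{Step 1: moves.} Suppose that we have a colony $A$ at a stopping time. Restart the process with one individual in each patch of $A$, confined to $(\min A-C,\max A+C)$; here we identify $A$ with its positions at that time. By Lemma \ref{lem-boost}, each of the following moves succeeds with conditional probability at least $1-3\eps$.
\begin{itemize}
\item A \emph{right move} produces, within time $1$, a colony in $[a+1,a+C]$ for some $a\in A$.
\item A \emph{left move} produces, within time $1$, a colony in $[a-C,a-1]$ for some $a\in A$.
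\item A \emph{waiting move} produces, after a time between $1/4$ and $1$, a colony in $[a-C,a+C]$ for some $a\in A$.
\end{itemize}
A move ends at the first time such a colony appears, and the next move starts from that colony. All these processes are dominated by the original one.

\emph{Step 2: cycles.} Let $z\in\R$, and take a colony within distance $2C+1$ of $z$. Make one waiting move. The new colony has diameter at most $2C$ and lies within $3C+1$ of $z$.

If it lies entirely to the left of $z$, make right moves until this is no longer so. Each of them raises the smallest position by at least $1$, so at most $3C+1$ are needed, and the last colony is within $C$ of $z$. If it lies entirely to the right of $z$, make left moves in the same way. Otherwise it is already within $2C$ of $z$.

We call this sequence a \emph{cycle aimed at $z$}. It has at most $T_1:=3C+2$ moves and lasts between $1/4$ and $T_1$. It is confined within $4C+1$ of $z$, and it ends with a colony within $2C$ of $z$.

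\emph{Step 3: blocks.} Say that a state at time $t$ is \emph{good at $z$} if the process started from it and confined to $(z-5C,z+5C)$ has, with probability at least $1-\sqrt\eps$, a colony within $2C$ of $z$ at some time in $[t,t+T_1]$. This property is increasing in the state, and the empty state is not good.

Start from a state that is good at $z$. Let $\eta'$ be the state at time $t+T_1$ of the process confined to $(z-6C,z+6C)$. We claim that
\begin{equation}\label{block}
\P(\eta'\text{ is good at both }z-1\text{ and }z+1)\ge1-(1+6m_0)\sqrt\eps,\qquad m_0:=(4T_1+1)T_1 .
\end{equation}
Let $H_0$ be the event that the colony in the definition of goodness appears. It is determined at time $t+T_1$, and $\P(H_0)\ge1-\sqrt\eps$. Let $z'=z\pm1$. On $H_0$, starting from the first such colony, run cycles aimed at $z'$ until one of them ends in $[t+T_1,t+2T_1]$. This takes at most $m_0$ moves. If $H$ is the event that they all succeed, then $\P(H_0\setminus H)\le3m_0\eps$.

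These moves take place inside $(z'-5C,z'+5C)$. So, on $H_0\cap H$, the process restarted from $\eta'$ and confined to that interval has a colony within $2C$ of $z'$ before time $t+2T_1$. Therefore, if $H_0$ holds and $\eta'$ is not good at $z'$, the conditional probability of $H^c$ given the past at time $t+T_1$ exceeds $\sqrt\eps$. It follows that
$$\P(H_0,\ \eta'\text{ is not good at }z')\le3m_0\sqrt\eps,$$
which proves \eqref{block}.

\emph{Step 4: conclusion.} From any $n$ occupied patches, a waiting move gives a colony of diameter at most $2C$. The resulting state is good at any position $z_0$ of this colony. Take that moment as the origin of time.

If the state at time $kT_1$ is good at $z_0+i$, let $\omega(i,k)$ be the indicator of the corresponding event in \eqref{block}. Otherwise set $\omega(i,k)=1$. Given the past at time $kT_1$, the variable $\omega(i,k)$ depends only on marks with positions within $6C$ of $z_0+i$. Hence Theorem \ref{thm-perc} applies with $D=12C$. Along an infinite path, the state at time $kT_1$ is good at $z_0+i_k$ for all $k$, so the population survives. This gives the first assertion when $\eps$ is small. Finally, $(A_0)$ shows that one individual produces a colony with positive probability.
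\end{proof}

\section{The role of the tails}\label{sec-tail}

Fix $s$ and $v$, and let $\xi^L$ be the founder process confined to $(-L,L)$. Let $\F^L$ be generated by the marks that lie in this strip; an arrow counts if both of its ends do.

An \emph{exit} is either an active arrow of $\xi^L$ that points out of the strip, or the sweeping of a patch. It has a time, a patch (the target of the arrow, or the swept patch) and a position outside $(-L,L)$. Given $\F^L$, the sweeps are known and the exit arrows form a Poisson process. The conditional mean number of exits up to time $T$ with position in a set $Z$ is
$$X^L(Z,T):=\int_0^T\sum_x\xi^L_t(x)\,J(Z+vt-x)\,dt+\#\{\text{sweeps up to time $T$ with position in }Z\}.$$
We write $X^L(Z):=X^L(Z,\infty)$, and
$$M^L:=\int_0^\infty\sum_x\xi_t^L(x)\,dt .$$
These variables are increasing and $\F^L$-measurable. We split the possible positions of an exit into
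$$Z^+:=[L,33L),\qquad Z^-:=(-33L,-L],\qquad Z^\infty:=\{|z|\ge33L\}.$$
Finally, consider the ordinary process started from one individual at the origin and confined to $(-r,r)$ with velocity $0$. Let $q_n(r)$ be the probability that it occupies at least $n$ patches at time $1$.

\begin{proposition}\label{prop-exit}
Let $\eps\in(0,1/6)$, $s\ge0$, $n>4e^{d_1s}/\eps$, $q>0$ and $\Lambda>0$. There is $K$, depending only on these numbers, with the following property. Suppose that
\begin{equation}\label{local}
|J|\le\Lambda,\qquad |v|\le L/8,\qquad q_n(L/4)\ge q,
\end{equation}
and that one of the following holds:
\begin{itemize}
\item[(a)] $\P(X^L(Z^+)\le K)<\eps^3$ and $\P(X^L(Z^-)\le K)<\eps^3$;
\item[(b)] $\P(X^L(Z^\infty)\le K)<\eps^3$.
\end{itemize}
Then $\cC(6\eps)$ holds.
\end{proposition}

The proof rests on two lemmas. The first one turns exits into colonies.

\begin{lemma}\label{lem-col}
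There is $K_1=K_1(\eps,n,q,\Lambda)$ with the following property. Assume \eqref{local}, and let $Z_1,Z_2$ be bounded intervals, disjoint from $(-L,L)$, such that $\P(X^L(Z_i)\le K_1)\le\eps^2$ for $i=1,2$. Put $L^*=L+\sup\{|z|:z\in Z_1\cup Z_2\}$. Then there is $T$ such that $\xi^{L^*}$ has each of the following with probability at least $1-5\eps$:
\begin{itemize}
\item a colony within $L/2$ of $Z_i$ at some time in $[0,T]$, for $i=1,2$;
\item a colony in $[-3L/2,3L/2]$ at some time in $[T/4,T]$.
\end{itemize}
\end{lemma}

The second one concentrates the far exits on a single scale.

\begin{lemma}\label{lem-double}
For $\delta\in(0,1/4)$, $s\ge0$ and $K_1>0$ there is $K_2=K_2(\delta,s,K_1)$ with the following property. Suppose that, for some $m>0$,
$$\P(M^L\ge m)\ge1-\delta,\qquad m\,J([32L,\infty))\ge K_2 .$$
Then there are $L'\ge L$, $m'>0$ and $\ell\ge32L'$ such that
$$\P(M^{L'}\ge m')\ge1-2\delta,\qquad m'J([\ell,2\ell))>K_1 .$$
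\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-exit}]
Take $K_1$ from Lemma \ref{lem-col} and $K_2$ from Lemma \ref{lem-double} with $\delta=\eps^3$. Let $K=\max(K_1,2K_2)$.

In case (a), apply Lemma \ref{lem-col} to $Z^+$ and $Z^-$. Here $L^*=34L\le CL/2$, so $\cC(6\eps)$ holds with $L/2$ in place of $L$.

In case (b), put $\bar J=J(\{|y|\ge32L\})$. We have $\bar J>0$ and $X^L(Z^\infty)\le M^L\bar J$. Hence $m=K/\bar J$ satisfies $\P(M^L\ge m)\ge1-\eps^3$. After reflecting the embedding if necessary, $mJ([32L,\infty))\ge K_2$.

Lemma \ref{lem-double} now gives $L'$, $m'$ and $\ell$, and \eqref{local} holds for $L'$. Let $Z=[\ell-L',2\ell+L']$. Since $X^{L'}(Z)\ge M^{L'}J([\ell,2\ell))$, we have
$$\P(X^{L'}(Z)\le K_1)\le2\eps^3\le\eps^2 .$$
Apply Lemma \ref{lem-col} with $Z_1=Z_2=Z$, and then pass to the velocity $v'=v+\ell/(2T)$. This lowers the positions at time $t$ by $\ell t/(2T)$. Since $L'\le\ell/32$, the new positions of the two colonies are respectively
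$$\text{at least }\ \ell-\tfrac32L'-\tfrac\ell2\ge\tfrac{\ell}{16},\qquad\text{and at most }\ \tfrac32L'-\tfrac\ell8\le-\tfrac\ell{16}.$$
Up to time $T$, the old strip of half-width $2\ell+2L'$ is contained in the new strip of half-width $3\ell\le C\ell/16$. So the first colony gives $(A_+)$, and the second gives both $(A_-)$ and $(A_0)$, with $\ell/16$ in place of $L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-double}]
Rescale so that $L=1$, and put $a_j=J([2^j,2^{j+1}))$. Choose $B$ such that
$$\exp\Big(-\frac{pB}{4(1+K_1)}\Big)\le\frac\delta2,$$
and let $K_2=4B+14K_1+1$. We argue by contradiction. Set
$$m_k=2^km,\qquad B_k=(k+1)B,\qquad\delta_k=(2-2^{-k})\delta .$$
We construct a finite or infinite sequence of integers $0=i_0<i_1<\cdots$ such that
\begin{equation}\label{induc}
\P\big(M^{2^{i_k}}\ge m_k\big)\ge1-\delta_k .
\end{equation}
Suppose that $i_k$ has been found, and write $r=2^{i_k}$. Since the conclusion of the lemma fails,
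\begin{equation}\label{small}
m_ka_j\le K_1\qquad\text{for all }j\ge i_k+5 .
\end{equation}
If $m_k\sum_{j\ge i_k+5}a_j\le B_k$, we stop. Otherwise, let $j^*$ be the first index for which $m_k\sum_{j=i_k+5}^{j^*}a_j>B_k$, and set $i_{k+1}=j^*+2$.

Let us prove \eqref{induc} for $k+1$. Among the indices $j\in[i_k+5,j^*]$, those of one parity satisfy $\sum m_ka_j\ge B_k/2$. We keep only these. Condition on $\F^r$, on the event $M^r\ge m_k$. The exit arrows whose displacement lies in $[2^j,2^{j+1})$ form independent Poisson processes, of total masses $M^ra_j\ge m_ka_j$.

For each $j$, take the first such arrow, if there is one. Start the ordinary process from one individual at its tip, confined to the translate of our strip that is centred there. With probability at least $p(1-\delta_k)\ge p/2$, this process lives a total individual time of at least $m_k$. We then call $j$ \emph{successful}.

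This process only uses marks with positions in $(2^j-2r,\,2^{j+1}+2r)$. These intervals are disjoint from each other and from $(-r,r)$. Hence the indices are successful independently. By \eqref{small} and the inequality $1-e^{-x}\ge x/(1+x)$, the index $j$ is successful with probability at least $pm_ka_j/(2+2K_1)$. So the conditional probability that no index is successful is at most
$$\exp\Big(-\frac{pB_k}{4(1+K_1)}\Big)\le2^{-k-1}\delta=\delta_{k+1}-\delta_k .$$
All these intervals lie in $(-2^{i_{k+1}},2^{i_{k+1}})$. If some index is successful, then $\xi^{2^{i_{k+1}}}$ dominates both $\xi^r$ and the new process, and these two live in disjoint regions. Thus $M^{2^{i_{k+1}}}\ge2m_k$, and \eqref{induc} holds for $k+1$.

By \eqref{small} and the minimality of $j^*$,
$$\sum_{j=i_k+5}^{i_{k+1}+4}a_j\le\frac{B_k+7K_1}{m_k}.$$
If the construction stops at step $k$, the same bound holds for $\sum_{j\ge i_k+5}a_j$. Summing over $k$, we obtain
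$$m\,J([32,\infty))\le\sum_{k\ge0}2^{-k}\big((k+1)B+7K_1\big)=4B+14K_1<K_2,$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-col}]
\emph{Step 1: the time scale.} Let $\zeta$ be the extinction time of $\xi^L$. We claim that there is $T_0<\infty$ with
\begin{equation}\label{T0}
\P(\zeta<T_0)\le\eps,\qquad\P(X^L(Z_i,T_0)\le K_1)\le\eps\quad(i=1,2).
\end{equation}
If $\P(\zeta<\infty)\le\eps$, any large $T_0$ will do. Otherwise choose $T_0$ with $\P(\zeta<T_0)\le\eps\le\P(\zeta\le T_0)$. On $\{\zeta\le T_0\}$ we have $X^L(Z_i,T_0)=X^L(Z_i)$. So Harris' inequality gives
$$\eps\,\P(X^L(Z_i,T_0)\le K_1)\le\P(X^L(Z_i)\le K_1)\le\eps^2,$$
and \eqref{T0} follows.

By (F1), $\E X^L(Z_i,T_0)\le2e^{\beta T_0}$ with $\beta=\Lambda+\max_kb_k$. Hence $e^{\beta T_0}\ge K_1/4$, and $T_0$ is as large as we wish when $K_1$ is large. We set $T=T_0+2$.

\emph{Step 2: trials.} Suppose that a patch is occupied in $\xi^{L^*}$ at a stopping time, and that its position is in $(-L,L)$ or within $|v|$ of $Z_i$. By \eqref{local}, with conditional probability at least $q$ it produces, one unit of time later, a colony within $L/4+|v|$ of that position. This does not require leaving $(-L^*,L^*)$. We call this a \emph{trial}. If trials start at least one unit of time apart, the probability that $j$ of them take place and all fail is at most $(1-q)^j$.

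On $\{\zeta\ge T_0\}$ we may start a trial in $(-L,L)$ at each integer time of $[T/4,T_0)$. For large $K_1$, this yields the last assertion of the lemma, with probability at least $1-2\eps$.

\emph{Step 3: colonies near $Z_i$.} Let $h$ be the inverse of an integer, with $d_1h\le\eps$. A \emph{cell} is a pair made of a patch and a time interval $((k-1)h,kh]$. A cell is \emph{hit} if it contains an exit that occurs by time $T_0$ with position in $Z_i$.

Given $\F^L$, cells are hit independently. Each cell contributes to $X^L(Z_i,T_0)$ an amount $w\le\kappa\Lambda+1$, and it is hit with probability at least $w/(\kappa\Lambda+2)$. Fix an integer $U$ with $(1-q)^{Uh/(2n)}\le\eps$. By \eqref{T0} and Chebyshev's inequality, if $K_1$ is large, then at least $U$ cells are hit with probability at least $1-2\eps$.

Consider the first $U$ cells to be hit. Each is hit at a stopping time, and its patch is then occupied in $\xi^{L^*}$. The patch suffers a $1$-death before the end of the cell with probability at most $d_1h\le\eps$. By Markov's inequality, this happens to at most half of these cells, with probability at least $1-2\eps$.

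So, with probability at least $1-4\eps$, there are at least $U/2$ pairs $(y,t)$ such that $t\in h\Z\cap[0,T_0+1]$ and $y$ is occupied at time $t$, with position within $|v|$ of $Z_i$. If $n$ of these pairs share the same time, we have a colony. If not, they involve at least $U/(2n)$ different times. We can then start at least $Uh/(2n)$ trials at successive stopping times at least one unit apart. The probability that this happens and that all the trials fail is at most $\eps$. Since $L/4+2|v|\le L/2$, the colony lies within $L/2$ of $Z_i$.
\end{proof}

\section{Continuity of the survival probability}\label{sec-cont}

It remains to find a strip with many exits. We do this for a sequence of kernels, so that one argument serves for both of our theorems. Let $\cN^r_t$ be the number of patches occupied at time $t$ by the founder process confined to $(-r,r)$ with velocity $0$.

\begin{proposition}\label{prop-nec}
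Fix $\kappa$, $b$ and $d$. Let $J_i$ be kernels on groups $\Gamma_i\subset\R$ with $|J_i|\le\Lambda$, and let $\P_i$ be the corresponding laws. Assume the following.
\begin{itemize}
\item[(P1)] $\alpha:=\inf_iJ_i([1,\infty))>0$.
\item[(P2)] For every $n$ there is $r$ such that $q_n(r)$, computed for $J_i$, has a positive lower limit as $i\to\infty$.
\item[(P3)] For every $\delta>0$ there is $s$ such that, for every $m$ and every large enough $t$, some $r$ satisfies $\liminf_i\P_i(\cN_t^r\ge m)>1-\delta$.
\end{itemize}
Then, for every $\eps>0$, condition $\cC(\eps)$ holds for all large $i$.
\end{proposition}

We first show how Theorem \ref{thm1} follows.

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $\theta>0$, so that $J\ne0$. Scale the embedding so that $J(1)>0$, and consider the constant sequence $J_i=J$. Then (P1) holds, and so does (P2) with $r=n+1$.

For $k\in\mathbb N$, let $S_k$ be the event that the process started from one individual at the origin at time $k$ survives. The sequence $(S_k)$ is stationary and ergodic, and $\P(S_0)=\theta>0$. So some $S_k$ occurs almost surely. The founder process survives on $\bigcup_{k\le s}S_k$, hence with probability tending to $1$ as $s\to\infty$. Now (P3) follows from (F3), since $\cN^r_t=\cN_t$ for large $r$, almost surely.

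Thus $\cC(\eps)$ holds for every $\eps>0$. Together with Proposition \ref{prop-suff} for $\gamma=1/2$, this proves (i).

By (F2), $\theta=\inf_t\P(\cN_t\ge1)$ is upper semicontinuous. In particular, it is continuous where it vanishes. Let now $\theta>0$ and $\gamma\in(0,1)$, and take $\eps$ from Proposition \ref{prop-suff}. Condition $\cC(\eps)$ holds with some colony size $n$. By (F3), there is $t$ such that the ordinary process satisfies $\P(\cN_t\ge n)>\theta-\gamma$. By (F2), both facts remain true for nearby parameters. For these, the survival probability is at least $(\theta-\gamma)(1-\gamma)$. This proves (ii).

Part (iii) follows from (ii), because $(1-\eps)J\chi_R\to J$ in $\ell^1$ as $\eps\to0$ and $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nec}]
Let $\eps\in(0,1/6)$; we prove $\cC(6\eps)$. All the constants below are independent of $i$, and all the estimates hold for large $i$. We omit the index $i$.

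\emph{Step 1: choice of the constants.} Put $\delta=\eps^9/4$, and take $s$ from (P3). Fix $n>4e^{d_1s}/\eps$. By (P2), there are $r_0$ and $q>0$ with $q_n(r_0)\ge q$. Take $K$ from Proposition \ref{prop-exit}.

Choose $c\in(0,e^{-1}]$ such that a patch which receives no immigrant is emptied within one unit of time, without emitting any arrow, with probability at least $c$.

Apply (P3) with $\delta'=c^{3K}\delta/3$ in place of $\delta$, which gives another value $s'$ of $s$. Fix an integer $m>\max(K,4e^{d_1s'}/\delta')$. By Lemma \ref{lem-boost}, for each fixed $t$ and all large $i$,
\begin{equation}\label{alive}
\P(\text{the process started from any $m$ occupied patches is extinct at time }t)\le c^{3K}\delta .
\end{equation}

We return to the value $s$. By (P3), there are $t_1\ge\max(s,8)$ and $r$ such that the event $G=\{\cN^r_{t_1}\ge m\}$ has probability at least $1-\delta$. Finally, choose $L>\max(4r_0,r)$ so large that
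$$V:=\frac{L-r}{t_1}\qquad\text{satisfies}\qquad\frac{2rmd_1}{V}\le\delta,$$
and such that $33L$ belongs to none of the groups $\Gamma_i$. Then $L$ belongs to none of them either.

For $|v|\le V$, condition \eqref{local} holds. Moreover, the strip contains the box $(-r,r)\times[0,t_1]$, so $G\in\F^L$.

\emph{Step 2: there are many exits.} Let $X=X^L(Z^+)+X^L(Z^-)+X^L(Z^\infty)$. We claim that
\begin{equation}\label{total}
\P(X\le3K)\le3\delta<\eps^9\qquad\text{for all }|v|\le V .
\end{equation}
Let $\zeta$ be the extinction time of $\xi^L$. Suppose that $\xi^L$ is alive at an integer time. By (P1), with conditional probability at least some $c'>0$, an occupied patch starts a chain of $\lceil2L+V\rceil$ successive $1$-arrows within the next unit of time, each of displacement at least $1$, and no $1$-death interrupts the chain. Such a chain cannot stay in the strip, so an exit occurs. Hence we can choose $t_2\ge t_1$ such that
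$$\P(\zeta>t_2,\ \text{there are fewer than }6K/\delta\text{ exits})\le\delta/2 .$$
Given $\F^L$, the mean number of exits is $X$. Markov's inequality therefore gives
\begin{equation}\label{late}
\P(X\le3K,\ \zeta>t_2)\le\delta .
\end{equation}

Now consider the event $E=G\cap\{X\le3K,\ \zeta\le t_2\}$, which belongs to $\F^L$. Given $\F^L$, with probability at least $c^X$, there is no exit arrow and every swept patch is emptied within one unit of time without emitting any arrow. Indeed, a swept patch never re-enters the strip, so these events involve disjoint sets of marks, all independent of $\F^L$. If this happens on $E$, the free founder process is extinct at time $t_2+1$. By the Markov property at time $t_1$ and \eqref{alive},
$$c^{3K}\,\P(E)\le\P(G,\ \text{the free founder process is extinct at time }t_2+1)\le c^{3K}\delta .$$
Thus $\P(E)\le\delta$. With \eqref{late} and $\P(G^c)\le\delta$, this proves \eqref{total}.

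\emph{Step 3: choice of the velocity.} By \eqref{total} and Harris' inequality, for every $|v|\le V$ at least one of the three numbers
$$\P(X^L(Z^+)\le K),\qquad\P(X^L(Z^-)\le K),\qquad\P(X^L(Z^\infty)\le K)$$
is smaller than $\eps^3$. If the third one is smaller than $\eps^3$ for some $v$, we conclude by case (b) of Proposition \ref{prop-exit}. Otherwise $[-V,V]$ is covered by the two sets
$$O^\pm=\{v\in[-V,V]:\ \P(X^L(Z^\pm)\le K)<\eps^3\}.$$

Neither set is empty. Indeed, for $v=V$, the left edge of the strip crosses $(-r,r)$ during $[t_1,t_1+2r/V]$. On $G$, select $m$ patches of $(-r,r)$ that are occupied at time $t_1$. With conditional probability at least $1-2rmd_1/V$, none of them suffers a $1$-death during the crossing. They are then all swept at position $-L$. Since $m>K$, we get $\P(X^L(Z^-)\le K)\le2\delta<\eps^3$. So $V\in O^-$, and likewise $-V\in O^+$.

Both sets are open in $[-V,V]$. To see this, fix $v$, and take a time $T$ at which no patch has position $\pm L$. By (F1), only finitely many patches and marks are relevant up to time $T$. Almost surely, none of these marks involves a patch that is on the edge of the strip at that moment. For $v\ne0$ this is because the crossing times form a deterministic countable set, and for $v=0$ it is because $L\notin\Gamma$. So the same transitions take place for all $v'$ near $v$, and the times of the sweeps depend continuously on $v'$. Moreover, $J(Z^\pm+v't-x)\to J(Z^\pm+vt-x)$ as $v'\to v$, for almost every $t$; when $v=0$ we use $L,33L\notin\Gamma$. Hence $X^L(Z^\pm,T)$ is almost surely continuous at $v$. By Fatou's lemma, and letting $T\to\infty$, the function $v\mapsto\P(X^L(Z^\pm)>K)$ is lower semicontinuous.

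Since $[-V,V]$ is connected, $O^+$ and $O^-$ have a common point. For this velocity, case (a) of Proposition \ref{prop-exit} applies.
\end{proof}

\section{Some asymptotics}\label{sec-asym}

\subsection{Extinction}

Let $g_k$ be the mean total individual time lived in an isolated patch that starts with $k$ individuals. Put $\Delta_k=g_k-g_{k-1}$ for $1\le k\le\kappa$, and $\Delta_{\kappa+1}=0$. Conditioning on the first jump gives
\begin{equation}\label{delta}
d_k\Delta_k=k+b_k\Delta_{k+1}\qquad(1\le k\le\kappa).
\end{equation}
In particular $\Delta_k>0$ for $k\le\kappa$, and $\Delta_1=\Theta$.

\begin{lemma}\label{lem-ext}
If $|J|\max_k\Delta_k\le1$, the population dies out.
\end{lemma}

\begin{proof}
By \eqref{delta}, the drift of $\sum_xg_{\eta(x)}$ is at most $(|J|\max_k\Delta_k-1)\sum_x\eta(x)\le0$. So this sum is a nonnegative supermartingale, and it stays bounded almost surely. It is at least $\Theta\cN_t$, and (F3) concludes.
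\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
By \eqref{delta}, $\Delta_k=(1+(b_k/k)\Delta_{k+1})/(d_k/k)$. Under (H3), backward induction on $k$ gives $\Delta_k\ge\Delta_{k+1}$. Hence $\max_k\Delta_k=\Theta$, and Lemma \ref{lem-ext} applies.
\end{proof}

\subsection{Diffuse kernels}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Suppose that the statement fails. Then there are kernels $J_i$, in arbitrary dimensions, for which the population dies out although $\cR\ge\rho$ and $\|J_i\|_\infty\to0$. By monotonicity we may assume that $|J_i|=\Lambda:=\rho/\Theta$. We check (P1)--(P3). Propositions \ref{prop-nec} and \ref{prop-suff} then give a contradiction.

Fix $\lambda\in(1/\Theta,\Lambda)$. Choose any embedding, and let $\ell_i>0$ be the smallest number such that $J_i([-\ell_i,\ell_i])\ge\lambda$. Then $J_i(\{|y|\ge\ell_i\})\ge\Lambda-\lambda$. After rescaling and possibly reflecting the embedding,
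$$J_i([-1,1])\ge\lambda,\qquad J_i([1,\infty))\ge\tfrac12(\Lambda-\lambda).$$
This gives (P1).

When $\|J_i\|_\infty\le\lambda/(2n)$, a greedy selection produces $n$ disjoint subsets of $[-1,1]$, each of $J_i$-mass at least $\lambda/(2n)$. Suppose that, during $[0,1]$, the origin sends a $1$-arrow into each subset, and that neither the origin nor the first target in each subset suffers a $1$-death. Then $n$ patches are occupied at time $1$. Hence
$$q_n(2)\ge e^{-(n+1)d_1}\big(1-e^{-\lambda/(2n)}\big)^n,$$
which gives (P2).

For (P3), choose a kernel $J_i'\le J_i$ of mass $\lambda$ supported in $[-1,1]$. Consider the branching system in which each patch evolves in isolation and, while it holds $k$ individuals, founds new patches at rate $\lambda k$. The displacements are independent with law $J_i'/\lambda$. As in the founder process, we erase the $1$-deaths of the first patch during $[0,s]$. If we forget the displacements, the law of this system does not depend on $i$.

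Each ordinary patch founds on average $\lambda\Theta>1$ others, and the first patch founds at least a Poisson number of mean $\lambda s$. So the system survives with probability larger than $1-\delta/2$ if $s$ is large. On survival, its number of occupied patches tends to infinity, as in (F3). Thus, for every $m$ and all large $t$, this number is at least $m$ at time $t$ with probability larger than $1-\delta/2$.

Let $Y$ be the number of patches founded up to time $t$, the first one included. We have $\E Y^2<\infty$, and all these patches lie in $(-Y,Y)$. Given the genealogy, the difference between the locations of two distinct patches contains an independent displacement. So two patches share a site with probability at most $\E Y^2\,\|J_i\|_\infty/\lambda$, which tends to $0$.

As long as no two patches share a site, the branching system can be coupled to coincide with the founder process of kernel $J_i'$. The latter is dominated by the founder process of kernel $J_i$. Choosing $r$ with $\P(Y>r)<\delta/2$, we obtain (P3).
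\end{proof}

\subsection{Uniform bounds and the contact process}

\begin{proof}[Proof of Theorem \ref{thm2}(iii)]
Let $\lambda_0=2/\Theta$, and let $\sigma$ be given by (ii) for $\rho=2$. Suppose that $|J|\ge\lambda_0$.

If $\lambda_0\|J\|_\infty\le\sigma|J|$, then the population persists with the smaller kernel $\lambda_0J/|J|$, by (ii).

Otherwise some $y$ satisfies $J(y)>\sigma|J|/\lambda_0$. Keep only the $1$-deaths and the $1$-arrows of displacement $y$. They define a one-sided nearest-neighbour contact process on $\Z y$, which is dominated by the set of occupied patches. This process survives when $J(y)/d_1$ exceeds an absolute constant \cite{Ha,Li}. That is the case when $|J|$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $\Theta=1$. By Theorem \ref{thm2}, $1\le\lambda_c(\mu)\le\lambda^*$, and $\lambda_c(\mu_i)\to1$ whenever $\|\mu_i\|_\infty\to0$. Part (iii) holds because $|J\chi_R|\ge\lambda^*$ for large $R$. Part (i) follows from Theorem \ref{thm1}(ii), since $\theta=0$ for $\lambda<\lambda_c(\mu)$, and $\theta(\lambda\mu\chi_R)\to\theta(\lambda\mu)>0$ for $\lambda>\lambda_c(\mu)$.

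It remains to prove the lower bound in (ii). Suppose that the process with kernel $J=\lambda\mu$ survives. By duality \cite{Li}, the process with the reflected kernel has a translation-invariant stationary law of density $u>0$. Let $u_2(y)$ be the probability under this law that $0$ and $y$ are both occupied. Stationarity for one patch and for two patches gives
$$u=\sum_yJ(y)\big(u-u_2(y)\big),\qquad2u_2(y)\ge J(y)\big(u-u_2(y)\big).$$
Hence $u_2(y)\ge uJ(y)/(2+J(y))$. Since $\lambda\ge1$,
$$\lambda-1=\sum_yJ(y)\frac{u_2(y)}u\ge\sum_y\frac{J(y)^2}{2+J(y)}\ge\frac13\|\mu\|_\infty^2 .\qedhere$$
\end{proof}

\section{Conclusion}

For the population of individuals in a homogeneous habitat, we have answered (Q1) for every summable kernel. Persistence can always be detected in a bounded region and in bounded time, and the survival probability is continuous. As for (Q2), the condition $\cR>1$ is necessary under (H3), and it becomes sufficient as the largest atom of the kernel tends to zero. A large enough output of dispersers guarantees persistence, whatever the shape of the kernel.

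These results concern the stochastic model, and they add nothing to the spectral theory of \eqref{pde}. Several problems remain. Our argument uses translation invariance throughout, and we have not treated periodic or random habitats. It steers the population in one direction only, so it does not estimate the lifetime of a population in a large bounded niche of dimension $N\ge2$. It also gives no useful value for $\sigma$ or $\lambda^*$. It would be interesting to know which kernel has the largest critical rate.

\end{document}
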